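# Local existence and uniqueness for the semiclassical Einstein equations without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness of smooth solutions, with Hadamard states, of the nonlinear semiclassical Einstein–Klein–Gordon equations in four dimensions. The Cauchy surface is compact and the curvature coupling is any $\xi\ne1/6$. No symmetry, analyticity or smallness is assumed. We also construct solutions with no symmetry. The proof extends the retarded inversion of the Källén–Lehmann response, due to Meda and Pinamonti in flat space, to arbitrary spacetimes.

## 1. The problem and the results

Let $\Sigma$ be a closed, connected, orientable 3-manifold. We use signature $(-+++)$ and write $P=-\nabla^a\nabla_a$ on tensors and $P_\phi=P+m^2+\xi R$. A *state* means its two-point function $\omega$, a positive bisolution of $P_\phi$ with the canonical commutator. The semiclassical Einstein equation is
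$$E(g,\omega):=\langle T\rangle_\omega+\alpha I+\alpha'J-\kappa^{-1}(G+\Lambda g)=0.\tag{1}$$
Here $\langle T\rangle_\omega$ is the renormalized stress tensor and $I,J$ are the variations of the two curvature-squared actions. The constants $\kappa>0$, $m\ge0$ and $\Lambda,\alpha,\alpha'\in\mathbb R$ are arbitrary.

In Gaussian coordinates $g=-dt^2+\bar g_t$, the *data* of $(g,\omega)$ are $\bar g$, $\partial_t\bar g$ and the Cauchy data of $\omega$, all at $t=0$. Call data *admissible* if they are induced by a smooth metric $g_0$ and a Hadamard state $\omega_0$ such that $E(g_0,\omega_0)$ vanishes to infinite order on $\Sigma$. This is plainly necessary for a smooth solution to exist. It is the infinite tower of constraints called the *surface Hadamard condition* in [1]. There it is described by an iterative procedure, whose outcome we take as the definition.

**Theorem A.** *Let $\xi\neq1/6$. All admissible data are induced by a solution of (1) on some $(-\tau,\tau)\times\Sigma$, with $g$ smooth and globally hyperbolic and $\omega$ Hadamard. Two such solutions with the same data agree near $\Sigma$ in Gaussian coordinates.*

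**Theorem B.** *Let $\xi\ne1/6$. There is $\varepsilon_*(\xi)>0$ with the following property. Let $g_0=-dt^2+\bar g_t$ be any smooth metric and $\omega_0$ a Hadamard state for it. Suppose that, for some positive function $\mu$,*
$$|E(g_0,\omega_0)+\mu\,(3dt^2+\bar g)|<\varepsilon_*\mu\quad\text{on }\Sigma,$$
*in the norm of $dt^2+\bar g$. Then (1) has a solution whose metric has the same Taylor series on $\Sigma$ as $g_0$.*

For example, take any $\bar g$, and let $\partial_t\bar g$ be a large constant multiple of it. Choose $\partial_t^2\bar g$ so that $G+\Lambda g$ is a positive multiple of $3dt^2+\bar g$ on $\Sigma$. All higher derivatives are free. The hypothesis holds for small $\kappa$, also after a $C^2$-small change of $g_0$. If four curvature scalars of $g_0$ have independent differentials at a point of $\Sigma$, the solution has no Killing field.

### Previous results

- For flat Robertson–Walker metrics, existence was proved by Pinamonti and Siemssen [3] for conformal coupling. General coupling was treated by Gottschalk and Siemssen [4] and by Meda, Pinamonti and Siemssen [5].
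- Static solutions were studied by Sanders and by Juárez-Aubry [6]. Juárez-Aubry and Modak [7] treated massless conformal fields on conformally static spacetimes.
- Galanda, Meda, Murro, Pinamonti and Schmid [8] proved in 2026 that a forcing problem for the *linearization at Minkowski space* is well posed. They note that a general theory of the Cauchy problem is missing.
- Juárez-Aubry, Kay, Miramontes and Sudarsky [1, §1] conjectured that surface Hadamard data have a unique Hadamard development; see also [2, §4]. They also posed the problem of exhibiting such data.

Theorem A proves this conjecture locally in time, for compact $\Sigma$ and $\xi\ne1/6$. This includes minimal coupling. Theorem B supplies a large class of data. We do not treat conformal coupling, noncompact $\Sigma$, continuous dependence on the data, or uniformity as $\kappa\to0$.

### Method

Meda and Pinamonti [9] use the Källén–Lehmann representation to write the quantum response as a logarithmic function of the wave operator. They keep this function in the principal part and construct a retarded inverse. The logarithm goes back to Horowitz [10], and a one-dimensional inversion appears in [5].

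In §3 we construct and invert a curved-space logarithm $L$. The linearization of (1) has a pole of order six along the whole light cone, whereas $LP^2$ controls only order four. In §4 we show that, on divergence-free and pure-trace perturbations, the excess is a Hessian. In §5 we cancel it by choosing the trace part. A Nash–Moser iteration then gives existence.

The hypothesis on $\xi$ enters through the following map on spatial symmetric tensors, which is invertible exactly when $\xi\ne1/6$:
$$\mathcal NZ=Z+(4\xi-1)(\operatorname{tr}Z)\,\bar g.$$

## 2. Dependence of the stress tensor on the metric

### Standard facts

Let $\rho(x,y)$ be the signed squared geodesic distance, so that $\rho_a\rho^a=4\rho$ with $\rho_a=\nabla_a\rho$. Primed indices and operators refer to $y$. The usual $i0$ prescription is understood in $\rho^{-j}$ and $\log\rho$.

**(F1)** [11, 12] The Hadamard parametrix is
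$$H_N=U\rho^{-1}+V_N\log\rho,\qquad V_N=\sum_{n\le N}v_n\rho^n.$$
The functions $U,v_n$ are real, smooth and symmetric, and solve transport equations along geodesics. In either variable, $P_\phi H_N$ is a smooth function plus a smooth multiple of $\rho^N\log\rho$. A Hadamard state is smooth at spacelike separation and has $\omega-H_N\in C^N$ for all $N$. Hadamard states exist, and the property propagates from any neighbourhood of a Cauchy surface.

**(F2)** [12] For classical solutions,
$$T_{ab}=\nabla_a\phi\nabla_b\phi+\mathcal S_{ab}\phi^2,\qquad \mathcal S_{ab}=-\xi\nabla_a\nabla_b+(\tfrac14-\xi)g_{ab}P+\xi R_{ab},$$
and $\operatorname{tr}T=((\tfrac12-3\xi)P-m^2)\phi^2$. Write $T[w]$ for this expression with $\phi(x)\phi(y)$ replaced by $w(x,y)$. Then $\langle T\rangle_\omega$ equals $T[\omega-H_N]$ plus a local curvature polynomial of dimension at most four. The tensor $E$ is covariant and $\operatorname{div}E=0$.

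**(F3)** [13] Vary the metric by $h$, keeping the state fixed in the past. At $x\notin\operatorname{supp}h$, the variation of $\langle T\rangle$ is the retarded commutator, a fixed nonzero multiple of
$$\int_{t(y)<t(x)}\operatorname{Im}K_{ab}{}^{c'd'}(x,y)\,h_{c'd'}(y)\,d\mathrm{vol}(y).$$
With symmetrization in each index pair,
$$K_{abc'd'}=\omega_{;ac'}\omega_{;bd'}+\mathcal S'_{c'd'}(\omega_{;a}\omega_{;b})+\mathcal S_{ab}(\omega_{;c'}\omega_{;d'})+\mathcal S_{ab}\mathcal S'_{c'd'}\omega^2.\tag{2}$$

### Setting

Fix $g_0$ in Gaussian form on $[-1,1]\times\Sigma$ and a Hadamard state $\omega_0$. Fix a global frame, which exists because $\Sigma$ is parallelizable. Let $\partial^\alpha$ denote products of its vector fields, acting on components.

Consider $g=g_0+u$ with $u=0$ for $t\le-\tau_0$ and $\|u\|_{C^{r_0}}\le\varepsilon_0$. Let $\omega_g$ be the state that equals $\omega_0$ for $t<-\tau_0$, and put $E(g)=E(g,\omega_g)$.

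We work in the slab $|t|\le2\tau_0$. Let $d$ be the $\bar g$-distance between spatial projections. Take $\tau_0,\varepsilon_0$ so small that:

- causally related points have $d\le5\tau_0$;
- points with $d\le40\tau_0$ lie in a convex normal neighbourhood;
- geodesics between such points of $\{t=-2\tau_0\}$ stay in $\{t<-\tau_0\}$.

For $\theta\ge1$, write $f=O_\theta(\epsilon)$ if $\|f\|_{C^j}\le C_j\epsilon\theta^j$ for all $j$. Call $g$ *$\theta$-regular* if it is as above and $\partial^{r_0}u=O_\theta(1)$. Constants are always independent of $\theta$, and each depends on finitely many of the constants in the hypotheses.

**Lemma 1.** *There is an absolute constant $c$ with the following property. If $g$ is $\theta$-regular and $h_1,h_2=O_\theta(1)$ vanish for $t\le-\tau_0$, then $E(g)$, $E'(g)h_1$ and $E''(g)(h_1,h_2)$ are $O_\theta(\theta^c)$.*

*Proof.* Let $\chi\in C_c^\infty(-2,2)$ equal 1 on $[-1,1]$. Put
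$$\ell=20\tau_0/\theta,\qquad H=\chi(d/\ell)H_N,\qquad w=\omega_g-H.$$
Let $\mathsf w(t)$ be the restriction of $(w,\partial_tw,\partial_{t'}w,\partial_t\partial_{t'}w)$ to $t'=t$. If $\mathsf A(t)$ generates the Klein–Gordon evolution of Cauchy data, then
$$\partial_t\mathsf w=(\mathsf A\otimes1+1\otimes\mathsf A)\mathsf w+\mathsf e.\tag{3}$$
The source $\mathsf e$ is linear in the equal-time values of $P_\phi H$, $P_\phi'H$ and their first derivatives.

In coordinates dilated by $\theta$, the metric has bounded derivatives of all orders and the cutoff has fixed size. Distinct points at equal times are spacelike separated, so terms containing derivatives of the cutoff are smooth. By (F1),
$$\|\mathsf e\|_{C^j}\le C\theta^{6+j}\qquad(j\le N-2).$$
The same bound holds for $\mathsf w(-2\tau_0)$, which is a fixed $C^{N-2}$ kernel plus the Cauchy data of $(\chi(d/20\tau_0)-\chi(d/\ell))H_N$.

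The energy estimate bounds the evolution, uniformly in $\theta$, in the Hilbert norm with square
$$\sum_{|\alpha|\le j}\theta^{-2|\alpha|}\|\partial^\alpha\cdot\|^2_{H^1\times L^2}.$$
So its tensor square is uniformly bounded on the Hilbert tensor product. Duhamel's formula and Sobolev embedding give $\|\mathsf w\|_{C^j}\le C\theta^{c+j}$ when $N\ge3j+c$. Time derivatives are recovered from (3). By (F2), this bounds $E(g)$.

For the variations, differentiate (3) along $g+s_1h_1+s_2h_2$. The resulting equations have the same form. Their sources obey the same bounds with a larger $c$, because the $h_i$ have bounded derivatives in the dilated coordinates. ∎

Fix a large integer $r_1$. Call a smooth function $a$, depending on the $\theta$-regular metric $g$, *controlled* if
$$\|a\|_{C^{r_1}}\le C\quad\text{and}\quad\|a\|_{C^j}\le C_j\theta^{bj}\ \text{ for all }j,$$
with $b$ independent of $j$ and $g$.

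**Lemma 2.** *Let $r_0$ be large in terms of $r_1$. Then $E'(g)h$ is controlled for each fixed $h$. On $\{d\le20\tau_0\}$,*
$$\omega_g=U\rho^{-1}+V\log\rho+W,\tag{4}$$
*with $\rho,U,V,W$ real and controlled.*

*Proof.* Differentiating the geodesic and transport equations shows that the exponential map, $\rho$ and $U$ are controlled, and that $\|v_n\|_{C^j}\le C_{n,j}\theta^{2n+j}$. Any prescribed finite set of these norms is bounded once $r_0$ is large.

Repeat the proof of Lemma 1 with $\ell=20\tau_0$. Pass to unequal times by solving $P_\phi w=-P_\phi H$ from $t=t'$. For $N=3j+c$ this gives $\|w\|_{C^j}\le C\theta^{bj}$. For $N=N_0:=3r_1+c$ and $r_0$ large, it gives $\|w\|_{C^{r_1}}\le C$, and likewise $\|E'(g)h\|_{C^{r_1}}\le C$. With Lemma 1 this proves the first claim.

Set
$$V=V_{N_0}+\sum_{n>N_0}\chi(\mu_n\theta^3\rho)\,v_n\rho^n.$$
For $j<n$, the $n$th summand, with or without a factor $\log\rho$, has $C^j$ norm at most $C_{n,j}\theta^{2n}(\mu_n\theta^3)^{j+1-n}$. Choose $\mu_n$, independent of $\theta$, so that this is at most $2^{-n}$ whenever $n\ge3j+3$. Then $V$ is controlled. So is $W=w+(V_N-V)\log\rho$: use $N=N_0$ for $j\le r_1$, and $N=3j+c$ otherwise.

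It remains to make $W$ real. Since $\operatorname{Im}W=0$ for $\rho>0$, the function $\tilde V=\pi^{-1}\operatorname{sgn}(t-t')\operatorname{Im}W$ is smooth and flat on $\{\rho=0\}$. Replace $(V,W)$ by $(V+\tilde V,\ \operatorname{Re}W-\tilde V\log|\rho|)$. The distance to $\{\rho=0\}$ is $O(|\rho|^{1/2})$, so
$$|\partial^j\tilde V|\le C\|W\|_{C^{j+2n}}|\rho|^n.$$
Control is therefore preserved if we start from a larger $r_1$. ∎

Sections 3–5 use finitely many coefficients, obtained from these functions by a bounded number of differentiations. Their $L^2$ estimates involve an absolute number $r_*$ of further derivatives. We fix $r_1$ large enough for this, and continue to call these coefficients controlled. We then fix $\lambda\ge1$ so that, with $\Theta=\theta^\lambda$, they all satisfy
$$\|a\|_{C^{r_*+j}}\le C_j\Theta^j\qquad(j\ge0).\tag{5}$$

## 3. The logarithm of the wave operator

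Let $0<\tau\le\tau_0$. Let $C_+^\infty$ be the space of smooth tensor fields on $\{t\le\tau\}$ that vanish for $t\le0$. For an integer $s\ge0$ put
$$\|f\|^2=\sum_{|\alpha|\le s}\Theta^{-2|\alpha|}\|e^{-\gamma t}\partial^\alpha f\|_{L^2}^2 .$$
The estimates in §§3–5 hold for every $s$ and all $\gamma\ge\gamma_s$. Both $\gamma_s$ and the constants are independent of $\theta$ and $\tau$, and the constants are independent of $\gamma$. "Bounded" is meant in this sense. Inverses of wave operators are retarded.

**Lemma 3.** *Let $\mathcal W$ be a product of $n\le3$ factors. Suppose each is either $P$ or a controlled differential operator of order at most one, and at least one is of the second kind. Then $\|\mathcal Wf\|\le C\gamma^{-1}\|P^nf\|$.*

*Proof.* The weighted energy estimate, commuted with derivatives using (5), gives for $j\le2$
$$\gamma\sum_{|\alpha|\le j+1}\|\partial^\alpha f\|\le C\sum_{|\alpha|\le j}\|\partial^\alpha Pf\|.$$
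A commutator with $P$ raises the order by at most one. Hence $\mathcal W=\sum_{j\ge1}\mathcal D_jP^{n-j}$ with $\mathcal D_j$ of order at most $j$. Apply the estimate $j$ times to the $j$th term. ∎

The retarded Riesz kernels [14] are
$$R_z=\frac{2^{1-2z}}{\pi\Gamma(z)\Gamma(z-1)}(-\rho)^{z-2}\,\mathbf 1_{y\in J^-(x)},$$
continued to entire functions of $z$. In normal coordinates at $x$ they are the flat Riesz distributions. Thus $R_0$ is the Dirac mass, and $P_0R_z=R_{z-1}$ for the flat wave operator $P_0$.

For a controlled bitensor $a(x,y)$, let $[a]_z$ be the operator with kernel $aR_z$. Write $[a]'_z$ and $[a]_z^{(l)}$ for its $z$-derivatives, and $a^\Delta(x)=a(x,x)$. With $\wp$ the parallel transport, define
$$L=-[\wp]_0' .$$
In Minkowski space $L$ is the retarded $\log P$.

**Proposition 4.** *The following hold, with all new amplitudes controlled and independent of $z$.*

1. *$[a]_{z-1}=[a]_zP+\sum_i[a_i]_z\mathcal D_i$, where each $\mathcal D_i$ has order at most one.*
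2. *$P[a]_z=[a]_{z-1}+(z-1)^{-1}[a_1]_{z-1}+[a_2]_z$ for $z\ne1$, with $a_1^\Delta=0$.*
3. *$\operatorname{div}L=L\operatorname{div}+[a]'_0$ for some $a$.*
4. *The operators $[a]_z^{(l)}$ for $z>0$, and $[a]'_0+La^\Delta$, are bounded.*
5. *$L$ is a bijection of $C_+^\infty$, and $\|L^{-1}f\|\le\|f\|/\log\gamma$.*

*Proof.* (1) In normal coordinates $v$ at $x$, absorb the volume factor into $a$ and write $\langle R_{z-1},af\rangle=\langle R_z,P_0(af)\rangle$. The second-order part of $P_0-P$ is $(g^{\mu\nu}-\eta^{\mu\nu})\partial_\mu\partial_\nu$. The Gauss lemma gives $(g^{\mu\nu}-\eta^{\mu\nu})v_\mu=0$, and hence $(g^{\mu\nu}-\eta^{\mu\nu})\partial_\mu R_z=0$. One integration by parts therefore reduces this term to first order.

(2) For large $\operatorname{Re}z$ we have $\nabla_aR_z=-\rho_aR_{z-1}/(4(z-1))$. Differentiating again gives the formula, with
$$4a_1=(\nabla^b\rho_b-8)a+2\rho^b\nabla_ba,\qquad a_2=Pa.$$
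Continue analytically in $z$.

(3) Use $\wp^{a}{}_{a'}\rho_a=-\rho_{a'}$ and integrate by parts in $y$.

(4) Take an orthonormal frame with $e_0$ the future unit normal to the slices. For $\mathbf u\in\mathbb R^3$ with $|\mathbf u|<2$, put
$$Y(x,r,\mathbf u)=\exp_x\big(rn(-e_0+u^ie_i)\big),$$
where the smooth function $n(x,r,\mathbf u)>0$ is fixed by $t(Y)=t(x)-r$. In these coordinates, for $\operatorname{Re}z>0$,
$$[a]_z=\frac2{\Gamma(z)}\int_0^{\tau_0}r^{2z-1}M_z(r)\,dr,\tag{6}$$
where
$$M_z(r)f(x)=\big\langle\mu_z,\ n^{2z}(1+r\partial_r\log n)\,a(x,Y)f(Y)\big\rangle,\qquad \mu_z(\mathbf u)=\frac{(1-|\mathbf u|^2)_+^{z-2}}{4^z\pi\Gamma(z-1)}.$$
The distribution $\mu_z$ is entire in $z$, and $\int\mu_0=1$.

For fixed $t$, the operator $M_z(r)$ maps functions on $\Sigma_{t-r}$ to functions on $\Sigma_t$. Dilate spatial coordinates by $1/r$. Its kernel then lies within bounded distance of the diagonal and is conormal to $\{|\mathbf u|=1\}$. On each unit patch this hypersurface is an $O(r)$ perturbation of a family of translates of an ellipsoid. For small $\tau_0$, its conormal bundle is therefore a uniformly nondegenerate local canonical graph.

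Thus $M_z(r)$ is a Fourier integral operator of order $-\operatorname{Re}z$. Operators of order at most zero associated with local canonical graphs are $L^2$ bounded, with a bound involving finitely many derivatives [15, Theorem 25.3.1]. Derivatives in $x$ produce operators of the same form acting on derivatives of $f$. Using (5), we obtain, locally uniformly in $z$,
$$\|M_z(r)\|\le Ce^{-\gamma r}\qquad(\operatorname{Re}z\ge0).$$
With (6) and Cauchy's formula, this bounds $[a]_z^{(l)}$ for $z>0$.

Subtracting $M_z(0)$ in (6) and differentiating at $z=0$ gives
$$-[a]'_0=2\int_0^{\tau_0}\big(a^\Delta-M_0(r)\big)\frac{dr}r+\text{(a bounded multiplication operator)}.\tag{7}$$
If $a^\Delta=0$, the amplitude of $M_0(r)$ contains a factor $r$, so $[a]_0'$ is bounded. Apply this to $a(x,y)-\wp(x,y)a^\Delta(y)$.

(5) By (4), up to a bounded operator, $L$ is given by (7) with $a=1$ acting on components. We claim that for this amplitude
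$$\|M_0(r)\|\le(1+Cr)e^{-\gamma r}.\tag{8}$$

Solve $P_\phi\phi=0$ with $(\phi,e_0\phi)=(0,f)$ on $\Sigma_{t-r}$. By the energy estimate, the map $f\mapsto e_0\phi|_{\Sigma_t}$ has $L^2$ norm at most $1+Cr$ for the induced measures $dS$. Its kernel is the $e_0$-derivative of the retarded Green function, which by (4) in Lemma 2 is $a_1R_1+a_2R_2$ with $a_1^\Delta=1$. We have
$$R_1=\frac{\delta(\rho)}{2\pi},\qquad -\rho=(rn)^2(1-|\mathbf u|^2),\qquad -e_0\rho=2rn,\qquad dS=(rn)^3(1+O(r))\,d\mathbf u.$$
So this kernel is $(1+O(r))\mu_0+O(r)\mu_1+O(r)\mu_2$, where each $O(r)$ is $r$ times a controlled function. It differs from $M_0(r)$ by an operator of norm $O(r)$. Changing the smooth measure also changes the amplitude only by $O(r)$. This proves (8) for $s=0$.

At $r=0$ we have $Y=x$, and the amplitude of $M_0$ equals 1. Hence every term of $[\partial^\alpha,M_0(r)]$ contains a factor $r$. With (5), this gives (8) for all $s$.

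Now define $L_\epsilon$ by restricting the integral in (7) to $r>\epsilon$, keeping the bounded terms. Then $L_\epsilon=2\log(\tau_0/\epsilon)-K_\epsilon$, and for $\epsilon<1/\gamma$,
$$\|K_\epsilon\|\le2\int_\epsilon^{\tau_0}e^{-\gamma r}\frac{dr}r+C\le2\log(\tau_0/\epsilon)-2\log\gamma+C'.$$
The Neumann series gives $\|L_\epsilon^{-1}\|\le(2\log\gamma-C')^{-1}\le1/\log\gamma$.

As a map $H^{s+1}\to H^s$, $M_0(r)-1$ is $O(r)$, so $L_\epsilon\to L$ in that norm. This proves $\|Lf\|\ge(\log\gamma)\|f\|$. For smooth $f$, the fields $L_\epsilon^{-1}f$ are eventually bounded in every $H^s$. A subsequence converges to a smooth preimage of $f$. ∎

Let $\mathcal I^n$ be the class of finite sums
$$\mathcal T=-[a]'_{-n}+[\tilde a]_{-n}+\sum_{j>-n,\ l\ge0}[a_{jl}]_j^{(l)},$$
with $j$ an integer. We call $a^\Delta$ the *leading coefficient*. By part 2, $P\mathcal I^1\subset\mathcal I^2$ with the same leading coefficient. For $\mathcal T\in\mathcal I^2$, apply part 1 twice, then parts 4 and 5 and Lemma 3. This gives
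$$\|L^{-1}\mathcal Tf-a^\Delta P^2f\|\le\frac C{\log\gamma}\|P^2f\|.\tag{9}$$
The same estimate, with $a^\Delta=0$, holds for controlled multiples of $P^2$ and for controlled differential operators of order at most two.

## 4. Structure of the linearized equation

Put $\mathcal E=E'(g)$ and $\beta=10(1-6\xi)^2>0$.

**Proposition 5.** *There are a universal constant $c_0\ne0$ and linear operators $A$, $B$ on $C^\infty_+$, with $B$ scalar-valued, such that*
$$c_0^{-1}\mathcal E(k+\psi g)=A(k,\psi)+(gP+\nabla\nabla)B(k,\psi)\quad\text{whenever }\operatorname{div}k=0.\tag{10}$$
*For all $k,\psi$, with $\sigma=\beta\psi+\frac{\beta-1}3\operatorname{tr}k$,*
$$\|L^{-1}A-P^2k\|+\|L^{-1}PB-P^2\sigma\|\le\frac C{\log\gamma}\big(\|P^2k\|+\|P^2\psi\|\big).\tag{11}$$

*Proof.* **Step 1: the kernel off the diagonal.** Let $\mathcal O_j$ consist of finite sums of terms $a\rho^{-j}$ and $a\rho^{1-j}\log^l\rho$, with $a$ real and controlled. Then $\omega_g\in\mathcal O_1$ and $\mathcal O_i\mathcal O_j\subset\mathcal O_{i+j}$.

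Both $\nabla$ and $\nabla'$ map $\mathcal O_j$ to $\mathcal O_{j+1}$. So do $P$ and $P'$, because $\rho_a\rho^a=4\rho$. Integrating in $\rho$ gives
$$\rho_{c'}\mathcal O_{j+1}\subset\nabla_{c'}\mathcal O_j+\mathcal O_j,\qquad \rho_a\rho_b\mathcal O_{j+2}\subset\nabla_a\nabla_b\mathcal O_j+\mathcal O_{j+1}\qquad(j\ge2).\tag{12}$$
We claim that
$$K\in\mathcal O_4+\nabla_a\nabla_b\mathcal O_3+\nabla_{(c'}(\mathcal O_5)_{d')},\qquad g^{c'd'}K_{abc'd'}\in\mathcal O_4+\nabla_a\nabla_b\mathcal O_3,\tag{13}$$
where the $\mathcal O_3$ kernels are scalars at $x$.

First,
$$\omega_{;a}\omega_{;b}\in U^2\rho_a\rho_b\rho^{-4}+\mathcal O_3\subset\nabla_a\nabla_b\mathcal O_2+\mathcal O_3,$$
and likewise with primes. Also $\omega^2\in\mathcal O_2$, and $\mathcal S_{ab}+\xi\nabla_a\nabla_b$ raises the class by only one. This proves the first inclusion for the last three terms of (2). It also proves the second, since by (F2)
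$$g^{c'd'}K_{abc'd'}=\big((\tfrac12-3\xi)P'-m^2\big)\big(\omega_{;a}\omega_{;b}+\mathcal S_{ab}\omega^2\big).$$

For the first term of (2), use $\omega_{;ac'}\in2U\rho_a\rho_{c'}\rho^{-3}+\mathcal O_2$. Subtracting $\frac1{30}\nabla_a\nabla_b\nabla_{c'}\nabla_{d'}(U^2\rho^{-2})$ removes the sixth-order pole. Every remaining term outside $\mathcal O_4$ lies in $\rho_{c'}\mathcal O_5$, $\rho_{d'}\mathcal O_5$ or $\rho_a\rho_b\mathcal O_5$. Now (12) proves (13).

The amplitudes produced here are universal polynomials in $m^2$, the metric, the curvature and covariant derivatives of $\rho,U,V,W$. They are dimensionally homogeneous when $m^2,V,W$ have dimension $(\text{length})^{-2}$.

Off the diagonal, the retarded part of $\operatorname{Im}\rho^{z-2}$ is
$$\pm\pi2^{2z-1}\sin(\pi z)\Gamma(z)\Gamma(z-1)R_z.$$
The prefactor has at most simple poles. Expanding at integers shows that, off the diagonal, the retarded imaginary part of a kernel in $\mathcal O_{n+2}$ is the kernel of an operator in $\mathcal I^n$. By (F3) and (13),
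$$\begin{aligned}\mathcal Eh&=A_1h+\nabla\nabla B_1h+C_1\operatorname{div}h+\mathcal D_1h,\\ \mathcal E(\psi g)&=A_2\psi+\nabla\nabla B_2\psi+\mathcal D_2\psi.\end{aligned}\tag{14}$$
Here $A_i\in\mathcal I^2$, $B_i\in\mathcal I^1$ and $C_1\in\mathcal I^3$. The kernels of the $\mathcal D_i$ are supported on the diagonal, so they are differential operators.

**Step 2: the local terms.** For each operator $\mathcal T$ forming a term of (14), let $\mathcal T^\flat$ be its counterpart for the massless Minkowski vacuum, with $G+\Lambda g$ omitted. Fix $g$ and $x$. In normal coordinates at $x$ put $h_\epsilon(v)=h(v/\epsilon)$, for a test field $h$. We claim
$$(\mathcal Th_\epsilon)(x)=(\mathcal T^\flat h_\epsilon)(0)+o(\epsilon^{-3}).\tag{15}$$

Dilate by $1/\epsilon$, which extracts a factor $\epsilon^{-4}$. On a fixed ball the metric becomes $\eta+O(\epsilon^2)$ in $C^\infty$. The quantities $m^2$, $V$, $W$ and $w=\omega_g-H_N$ become $O(\epsilon^2)$. Logarithms are shifted by multiples of $\log\epsilon$, equally in the curved and flat expressions.

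For the terms containing $A_i$, $B_i$ or $C_1$, the dilated amplitudes and exponential maps therefore differ from the flat ones by $O(\epsilon^2)$, up to powers of $\log\epsilon$. This proves (15) for them.

For $\mathcal E$, use the variation of (3) on this ball. No cutoff is needed, by finite propagation speed. The variation of $\mathsf w$ vanishes before $\operatorname{supp}h$. The coefficients and source of its equation differ from the flat ones by $O(\epsilon^2|\log\epsilon|)$. The energy estimate gives the same bound for the solutions, in any fixed $C^j$ norm if $N$ is large. The local curvature terms obey this bound too. So (15) holds for $\mathcal E$, and by subtraction for the $\mathcal D_i$.

Each $\epsilon^4(\mathcal T^\flat h_\epsilon)(0)$ is a polynomial in $\log\epsilon$. Thus $\mathcal D_i^\flat$ is a Poincaré-covariant differential operator, homogeneous of order four. By (15), $\mathcal D_i$ differs from its covariant version by an operator of order at most two. In particular there is no third-order error.

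Listing the covariant operators of order four, we see that for $\operatorname{div}k=0$ the field $\mathcal D_1k+\mathcal D_2\psi$ is a universal linear combination of
$$P^2k,\quad gP^2\operatorname{tr}k,\quad gP^2\psi,\quad\nabla\nabla P\operatorname{tr}k,\quad\nabla\nabla P\psi,$$
plus an operator of order at most two. The coefficients of the latter are controlled. To see this, apply (14) to finitely many fixed fields that are locally coordinate monomials, and use Lemma 2.

Collect all Hessian terms as $c_0\nabla\nabla B$, and let $c_0A$ be the remaining terms minus $c_0\,gPB$. Then (10) holds, and (9) applies to $A$ and $PB$.

**Step 3: the leading coefficients.** These are dimensionless, so by dilation they equal their flat values. We compute them from the Källén–Lehmann representation.

Consider two massless particles with spatial momenta $\pm\zeta$. By (F2), the matrix element of $T$ between this pair and the vacuum is purely spatial, and proportional to $\mathcal N(\zeta\otimes\zeta)$. The average of its tensor square over unit $\zeta$ is
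$$\tfrac2{15}\mathsf p_2+3(4\xi-\tfrac23)^2\mathsf p_0=\tfrac2{15}(\mathsf p_2+\beta\mathsf p_0),$$
where $\mathsf p_2$ and $\mathsf p_0$ project onto traceless and pure-trace spatial tensors.

Let $q=p\cdot p$ be the symbol of $P$, and $\varpi=\eta-p\otimes p/q$. Covariantly, $\mathsf p_0h=\frac13\varpi\,(\varpi^{ab}h_{ab})$ and $\mathsf p_2h=\varpi h\varpi-\mathsf p_0h$. The massless two-particle phase space is constant. Hence, modulo a polynomial, $\mathcal E^\flat$ has the retarded symbol
$$c_0q^2(\mathsf p_2+\beta\mathsf p_0)\int_0^\infty\Big(\frac1{M^2+1}-\frac1{M^2+q}\Big)dM^2=c_0q^2\log q\,(\mathsf p_2+\beta\mathsf p_0).$$
This defines $c_0\neq0$. If $p\cdot k=0$, then
$$(\mathsf p_2+\beta\mathsf p_0)(k+\psi\eta)=k+\varpi\sigma.$$

By Lorentz invariance, the leading coefficients of $A$ and $B$ have the forms $a_1k+\eta(a_2\operatorname{tr}k+a_3\psi)$ and $a_4\operatorname{tr}k+a_5\psi$, with constant $a_i$. Comparing coefficients of $q^2\log q$ in (10) gives
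$$a_1k+\eta(a_2\operatorname{tr}k+a_3\psi)+\varpi(a_4\operatorname{tr}k+a_5\psi)=k+\varpi\sigma.$$
Contracting with $p$ gives $a_2=a_3=0$. Taking $k$ traceless and $\psi=0$ gives $a_1=1$. So the leading coefficients are $k$ and $\sigma$, and (9) yields (11). ∎

## 5. Solving the linearized equation

Put $DX=g\operatorname{div}X-\mathcal L_Xg$. Then $P_1:=\operatorname{div}D=P-\mathrm{Ric}$, and
$$\Pi=1-DP_1^{-1}\operatorname{div}$$
projects onto divergence-free tensors.

Differentiating $\operatorname{div}E(g)=0$ gives
$$\operatorname{div}\mathcal Eh=\nabla h*E(g)+h*\nabla E(g),\tag{16}$$
where $*$ denotes contractions. The coefficients are controlled, since the proof of Lemma 2 applies equally to $E(g)$.

**Proposition 6.** *There is a linear operator $Q$ on $C^\infty_+$ with*
$$\Pi\mathcal EQ=\Pi,\qquad\|Qf\|\le C(\|f\|+\|\operatorname{div}f\|).$$

*Proof.* Let $\mathcal X=\{v\in C^\infty_+:\operatorname{div}Lv=0\}$, a closed space of symmetric 2-tensors. For $v\in\mathcal X$, parts 3–5 of Proposition 4 give $\|\operatorname{div}v\|\le C\|v\|$. Define
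$$k_0=P^{-2}v,\qquad X=P_1^{-1}\operatorname{div}k_0,\qquad k=k_0-DX,$$
so that $\operatorname{div}k=0$. The commutator $[P,\operatorname{div}]$ has order one. Lemma 3 therefore gives successively
$$\|P^2\operatorname{div}k_0\|\le C\|v\|,\qquad\|P^3X\|\le C\|v\|,\qquad\|P^2k-v\|\le C\gamma^{-1}\|v\|.$$

Next solve $L^{-1}PB(k,\psi)=0$ for $\psi$. Since $\beta\ne0$, we may take $P^2\sigma$ as the unknown. By (11), a Neumann series solves this equation, with $\|P^2\psi\|\le C\|v\|$. The series does not depend on $s$ or $\gamma$, so it converges in $C^\infty_+$. As $P$ is injective on $C^\infty_+$, we get $B(k,\psi)=0$.

Put $h(v)=k+\psi g$, so that $\mathcal Eh(v)=c_0A(k,\psi)$. The operator
$$\Phi v=c_0^{-1}L^{-1}\Pi\mathcal Eh(v)$$
maps $\mathcal X$ to itself, and
$$\Phi v-v=(L^{-1}A-P^2k)+(P^2k-v)-c_0^{-1}L^{-1}DP_1^{-1}\operatorname{div}\mathcal Eh(v).$$
By (11), (16) and Lemma 3, each term has norm at most $C\|v\|/\log\gamma$. Another Neumann series inverts $\Phi$ on $\mathcal X$. Set $Qf=c_0^{-1}h(\Phi^{-1}L^{-1}\Pi f)$. ∎

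Take $\gamma=\gamma_s$ and use Sobolev embedding. After increasing $c$, both $Q$ and $DP_1^{-1}$ map $O_\Theta(\epsilon)$ to $O_\Theta(\Theta^c\epsilon)$.

## 6. Existence

Let $(g_0,\omega_0)$ be as in the definition of admissibility. For $u$ vanishing on $t\le0$, let $F(u)$ equal $E(g_0+u)$ on $0\le t\le\tau$, and zero on $t<0$. Admissibility gives $F(u)\in C_+^\infty$. By causality, $F(u)$ depends only on $u$ in $t\le\tau$. We extend fields past $t=\tau$ by a Seeley extension operator, which is bounded on every $C^j$ uniformly in $\tau$.

Write $|\cdot|_j$ for $C^j$ norms. Choose smoothing operators $S_\theta$ that preserve vanishing on $t\le0$ and satisfy
$$|S_\theta v|_j\le C_j\theta^j|v|_0,\qquad|v-S_\theta v|_j\le C_{j,n}\theta^{-n}|v|_{j+n}.$$
For instance, convolve in charts with a Schwartz kernel supported in $t\ge0$, with integral one and vanishing higher moments.

We use a variant of the Nash–Moser method [17]. Our estimates allow $Q$ to raise the frequency from $\theta$ to $\Theta=\theta^\lambda$. To compensate, we make many corrections with the same $Q$ before smoothing. Put $\theta'=\Theta^2$ and $p_0=4\lambda(c+r_0)+4$.

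**Lemma 7.** *Fix the constants in the definition of $\theta$-regularity. For each $p\ge p_0$ there is $\theta_*(p)$, independent of $\tau$, with the following property. Suppose $\theta\ge\theta_*(p)$, $g_0+u$ is $\theta$-regular, $|u|_{r_0}\le\varepsilon_0/2$ and $|F(u)|_0\le\theta^{-p}$. Then there is $v$, vanishing for $t\le0$, with*
$$|v|_0\le\theta^{-p/2},\qquad|F(u+S_{\theta'}v)|_0\le\theta'^{-p-1}.$$

*Proof.* Interpolating with the bounds of Lemma 1 gives $F(u)=O_\theta(\theta^{1-p})$. Let $Q,\Pi,\mathcal E$ belong to $g=g_0+u$. Define
$$u_0=u,\qquad h_i=-QF(u_i),\qquad u_{i+1}=u_i+h_i.$$
We show by induction that $F(u_i)=O_\Theta(\theta^{1-p-i})$, with constants depending on $i$ and $p$.

If this holds up to $i$, then
$$h_i=O_\Theta(\Theta^c\theta^{1-p-i}),\qquad u_{i+1}-u=O_\Theta(\Theta^c\theta^{1-p}).$$
For large $\theta$, all metrics involved are $\Theta$-regular. By Taylor's formula and Lemma 1,
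$$F(u_{i+1})=e_i+O_\Theta(\Theta^{3c}\theta^{2-2p-i}),\qquad e_i=F(u_i)+\mathcal Eh_i.$$
Since $\Pi e_i=0$, we have $e_i=DP_1^{-1}\operatorname{div}_ge_i$. Conservation for $g_0+u_i$ and (16) give
$$\operatorname{div}_ge_i=(\operatorname{div}_g-\operatorname{div}_{g_0+u_i})F(u_i)+\nabla h_i*F(u)+h_i*\nabla F(u).$$
So $e_i=O_\Theta(\Theta^{3c}\theta^{2-2p-i})$ as well. Since $p\ge3c\lambda+2$, the induction closes.

Fix $i>2\lambda(p+1)$ and put $v=u_i-u$. Then $|v|_0\le\theta^{-p/2}$ for large $\theta$. Because $\theta'=\Theta^2$, we have $v-S_{\theta'}v=O_{\theta'}(\theta^{-n})$ for every $n$. Lemma 1 now gives the second bound. ∎

Start from $u^{(0)}=0$ and a large $\theta_0\ge\theta_*(p_0)$. Since $F(0)$ vanishes at $t=0$, we can choose $\tau$ so that $|F(0)|_0\le\theta_0^{-p_0}$. Apply Lemma 7 repeatedly, setting
$$\theta_{n+1}=\theta_n^{2\lambda},\qquad u^{(n+1)}=u^{(n)}+S_{\theta_{n+1}}v_n.$$
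Take $p_{n+1}=p_n+1$ if $\theta_{n+1}\ge\theta_*(p_n+1)$, and $p_{n+1}=p_n$ otherwise. Then
$$|u^{(n+1)}-u^{(n)}|_j\le C_j\theta_{n+1}^j\theta_n^{-p_n/2},$$
where $C_j$ depends only on the smoothing operators. As $\theta_{n+1}^{r_0}\theta_n^{-p_n/2}\le\theta_n^{-1}$, the hypotheses of the lemma persist with fixed constants. Since $p_n\to\infty$, the sequence converges in $C^\infty$. Its limit solves $F(u)=0$.

The limiting state has the prescribed Cauchy data, because $u=0$ for $t\le0$. Repeat the construction toward the past. The two metrics have the Taylor series of $g_0$ on $\Sigma$, so they glue smoothly. The state with the given Cauchy data is Hadamard for $t>0$, hence everywhere by (F1). Equation (1) holds for $t\ne0$, and at $t=0$ by continuity. This proves existence in Theorem A.

## 7. Uniqueness

**Lemma 8.** *Let $g_1,g_2$ be in Gaussian form, with Hadamard states inducing the same data. If $\xi\ne1/6$, then $g_2-g_1$ vanishes to infinite order on $\Sigma$.*

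*Proof.* We use the standard factorization [16]. Put $\mathfrak r=\frac12\operatorname{tr}\partial_t\bar g$. There is a pseudodifferential operator $b(t)$ with principal symbol $|\zeta|$ such that, modulo smoothing operators,
$$b^2+i\partial_tb+i\mathfrak rb=-\Delta_{\bar g_t}+m^2+\xi R,$$
and $(\partial_t+ib)\omega$ is smooth for every Hadamard state. The kernel $\omega|_{\Sigma\times\Sigma}$ defines an elliptic operator. So the data determine $b(0)$ modulo smoothing operators.

Suppose $\bar g_2-\bar g_1=t^nZ/n!+O(t^{n+1})$ with $n\ge2$. Expand the symbols in powers of $t$ and in homogeneous terms, giving weight one to $t$ and to $|\zeta|^{-1}$. Subtract the two equations. The lowest-weight part $e$ of the symbol of $b_2-b_1$ satisfies
$$(2|\zeta|+i\partial_t)e=-\frac{t^n}{n!}Z(\zeta,\zeta)-\frac i2\frac{t^{n-1}}{(n-1)!}|\zeta|\operatorname{tr}Z+\xi\frac{t^{n-2}}{(n-2)!}\operatorname{tr}Z .$$
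The unique solution polynomial in $t$ has
$$e|_{t=0}=-\frac1{2|\zeta|}\Big(\frac{-i}{2|\zeta|}\Big)^n(\mathcal NZ)(\zeta,\zeta).$$
This must vanish, so $Z=0$. Induct on $n$. ∎

Now take two solutions with the same data, and use the first as the background $g=g_0$. By Lemma 8, $h=(g_2-g_1)\mathbf 1_{t\ge0}$ is smooth. It satisfies $h_{0a}=0$ and $F(h)=F(0)=0$.

All norms below are on $\Omega=(\tau-\tau_0,\tau)\times\Sigma$, with constants independent of small $\tau$. Taylor's formula, Lemma 1 and interpolation give, for some $n$,
$$\|\mathcal Eh\|_{L^2}\le C\|h\|_{H^n}^2\le C\|h\|_{L^2}^{3/2}.\tag{17}$$

Covariance gives $\mathcal E\mathcal L_Xg=\mathcal L_XE(g)=0$. So the formal adjoint satisfies $\operatorname{div}\mathcal E^*=0$. Since $K(y,x)=\overline{K(x,y)}$, the off-diagonal kernel of $\mathcal E^*$ is the advanced version of (F3). Transposing (14) shows that $\mathcal E^*$ also satisfies (15), with flat counterpart $(\mathcal E^\flat)^*$. For a fixed smooth metric, these are all the properties used in §§4–5.

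The time reverse of Proposition 6 therefore applies to $\mathcal E^*$. For $f\in C_c^\infty(\Omega)$ it gives a field $v$, vanishing for $t\ge\tau$, with
$$\mathcal E^*v=\Pi_{\rm adv}f,\qquad\|v\|_{L^2}\le C\|f\|_{H^1}.$$
Here $\Pi_{\rm adv}$ is defined with the advanced inverse of $P_1$.

Put $\tilde h=\Pi_{\rm adv}^*h$. It has the form $h-\mathcal L_Xg$, where $X$ is smooth, vanishes for $t\le0$ and does not depend on $\tau$. From $\langle\tilde h,f\rangle=\langle\mathcal Eh,v\rangle$ we get $\|\tilde h\|_{H^{-1}}\le C\|\mathcal Eh\|_{L^2}$. Interpolating with $H^{11}$ gives
$$\|\tilde h\|_{H^2}\le C\|\mathcal Eh\|_{L^2}^{3/4}.$$

The condition $h_{0a}=0$ reads
$$2\partial_tX_0=-\tilde h_{00},\qquad\bar g_{ij}\partial_tX^j+\partial_iX_0=-\tilde h_{0i}.$$
Integrating gives $\|X\|_{H^1}\le C\|\tilde h\|_{H^2}$, and hence $\|h\|_{L^2}\le C\|\tilde h\|_{H^2}$. With (17),
$$\|h\|_{L^2}\le C\|h\|_{L^2}^{9/8}.$$
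Since $\|h\|_{L^2}\to0$ as $\tau\to0$, we have $h=0$ for small $\tau$. The same argument works toward the past. The states then agree because their Cauchy data do. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

Put $f=-E(g_0,\omega_0)$. Let $\mathcal B$ be the Fréchet space of smooth real symmetric bisolutions for $g_0$, and $\mathcal B_+$ its closed cone of elements of positive type. We identify a bisolution with its Cauchy data, regarded as an operator on $L^2(\Sigma)^2$.

For $w\in\mathcal B_+$, the sum $\omega_0+w$ is a Hadamard state, and $E(g_0,\omega_0+w)=T[w]-f$. Define
$$\mathsf j_nf=\big(f_{0a},\ (\partial_t^lf_{ij})_{l\le n}\big)\big|_{t=0},\qquad \mathsf T_nw=\mathsf j_nT[w],$$
with the $C^\infty(\Sigma)$ topology on the target. A conserved tensor with all $\mathsf j_n$ zero vanishes to infinite order on $\Sigma$. By §6, it suffices to find $w\in\mathcal B_+$ with $\mathsf T_nw=\mathsf j_nf$ for every $n$. We use high-frequency waves, as in Nash's embedding construction.

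**Step 1: waves.** Let $a$ be real and supported in a chart. Let $\varphi$ be a nonconstant linear function there, and $\zeta=d\varphi$. Let $\phi$ be the solution with Cauchy data $ae^{i\nu\varphi}(z_0,\nu|\zeta|z_1)$, and put
$$w^\nu=\operatorname{Re}(\phi\otimes\bar\phi)\in\mathcal B_+.$$
The exponentials cancel on the diagonal, so $\partial_t^nT[w^\nu]|_\Sigma$ is a polynomial in $\nu$ of degree at most $n+2$. Its top coefficient is $a^2$ times the $n$th time derivative, at $t=0$, of the stress tensor of the corresponding flat massless wave.

For $(z_0,z_1)=(1,-i)$, that stress tensor is $(\zeta-|\zeta|dt)^{\otimes2}$. For $(z_0,z_1)=(\cos\vartheta,-\sin\vartheta)$ it is
$$\tfrac12\big(|\zeta|^2dt^2+\zeta\otimes\zeta\big)+\tfrac12\cos(2|\zeta|t+2\vartheta)\,\mathcal N(\zeta\otimes\zeta).$$

The null squares span the traceless tensors, and their directional average is a multiple of $3dt^2+\bar g$. The second family has traces of both signs, since $\xi\neq1/6$. So $3dt^2+\bar g$ is interior to the convex cone these tensors generate. Choose $\varepsilon_*$ so that the ball of that radius about it lies in the cone. A partition of unity by squares then shows:

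**(a)** $\mathsf j_0f$ is an interior point of $\overline{\mathsf T_0\mathcal B_+}$.

For $n\ge1$, suitable choices of $\vartheta$ give the top coefficients $\pm2^{n-1}a^2|\zeta|^n\mathcal N(\zeta\otimes\zeta)$. Every smooth spatial symmetric tensor $Z$ is a finite sum of these. Multiplying the waves by $\nu^{-n-2}$ shows:

**(b)** For $n\ge1$ and any $Z$, there is a sequence in $\mathcal B_+$ whose Cauchy data tend to zero in $C^{n-1}$ and whose images under $\mathsf T_n$ tend to $(0,\dots,0,Z)$.

The top coefficient of a polynomial is a linear combination of its values. Hence, by induction on $n$, the map $\mathsf T_n$ on $\mathcal B$ is onto. It is therefore open.

**Step 2: room for positivity.** Let $\mathcal U_n\subset\mathcal B_+$ consist of the elements whose Cauchy data have $C^n$ norm at most $2^{-n}$. Let $\mathcal V_n$ be the interior of $\overline{\mathsf T_n\mathcal U_n}$. We claim that $\mathcal V_n$ is nonempty.

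Take $e=\epsilon(1-\Delta)^{-N}$ on $L^2(\Sigma)^2$, with $N$ large and $\epsilon$ small. For all $w$ in a neighbourhood of $0\in\mathcal B$, we have $e+w\ge0$ and
$$\exp(s\Delta)(e+w)\exp(s\Delta)\in\mathcal U_n\qquad(0<s\le1).$$
As $s\to0$, $\exp(2s\Delta)e\to e$ as pseudodifferential operators of order $1-2N$. For large $N$, the diagonal values of kernel derivatives of order at most $n+2$ therefore converge in $C^\infty(\Sigma)$. So $\mathsf T_ne+\mathsf T_nw\in\overline{\mathsf T_n\mathcal U_n}$. Since $\mathsf T_n$ is open, the claim follows.

Also $s\mathcal V_n\subset\mathcal V_n$ for $0<s\le1$, so $\mathcal V_n$ contains arbitrarily small elements.

**Step 3: induction.** We construct $w_n\in\mathcal B_+$ with
$$e_n:=\mathsf j_nf-\mathsf T_nw_n\in\mathcal V_n.$$
For $n=0$, take a small $y\in\mathcal V_0$ and use (a) to approximate $\mathsf j_0f-y$.

Given $w_n$, choose $y\in\mathcal V_{n+1}$ so small that $e_n-y_{\le n}\in\mathcal V_n$, where $y_{\le n}$ omits the last component. Approximate $e_n-y_{\le n}$ by $\mathsf T_nw'$ with $w'\in\mathcal U_n$. Then use (b) to correct the last component with some $w''\in\mathcal U_n$. For $w_{n+1}=w_n+w'+w''$, the residual $e_{n+1}$ can be made as close to $y$ as we wish, so that it lies in $\mathcal V_{n+1}$.

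The increments have $C^n$ norm at most $2^{1-n}$, so $w_n$ converges to some $w\in\mathcal B_+$. Since $e_n\in\overline{\mathsf T_n\mathcal U_n}$, each fixed component of $e_n$ is $O(2^{-n})$ in the supremum norm. Hence $\mathsf T_nw=\mathsf j_nf$ for all $n$. ∎
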